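\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\hyb}{\mathrm{hyb}}
\newcommand{\vp}{\varpi}

\begin{document}

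\title[Higher-genus mirror theorem for hybrid models]{A higher-genus mirror theorem and the conifold gap for the hybrid models of $X_{3,3}$ and $X_{2,2,2,2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Clader's mirror theorem computes the genus-zero invariants of the hybrid Landau-Ginzburg models of $X_{3,3}$ and $X_{2,2,2,2}$ from a hypergeometric $I$-function. We prove its counterpart in every genus $g\ge2$. The hybrid potential is a polynomial in generators built from the $I$-function and obeys the Feynman rule of the B-model. It is bounded at the large-radius point, and it has the conifold gap with the predicted leading coefficient. These properties determine it from lower genus up to $\lfloor (2g-2)/d\rfloor+1$ constants, where $d$ is the degree of the equations. The method also proves the conifold gap for the Gromov-Witten theory of every Calabi-Yau threefold complete intersection in projective space.
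\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Landau-Ginzburg/Calabi-Yau (LG/CY) correspondence compares two curve-counting theories attached to the same polynomials. Chiodo and Ruan \cite{CR} proved it in genus zero for the quintic. Clader \cite{Cl} constructed the Landau-Ginzburg side, called the hybrid model, for complete intersections of equal degrees. For $X_{3,3}\subset\P^5$ and $X_{2,2,2,2}\subset\P^7$, her main theorem expresses the genus-zero hybrid invariants through solutions of the Picard-Fuchs equation of the threefold.

Physics predicts that the same solutions govern every genus. The genus-$g$ potential should obey the Feynman rule of \cite{BCOV} and lie in the finitely generated ring of \cite{YY}. It should also satisfy the boundary conditions of \cite{HKQ}. The strongest of these is the \emph{conifold gap}: in the appropriate coordinate, the potential has a pole of order $2g-2$ at the conifold point and no other polar terms.

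For the quintic, finite generation and the Feynman rule, or the anomaly equations that it integrates, are theorems of Chang-Guo-Li \cite{CGL1,CGL2} and Guo-Janda-Ruan \cite{GJR1}. The all-genus LG/CY correspondence for the quintic appears in \cite{GJR2,Fermat}. Chang, Guo, You, and Zhang \cite{CGYZ} recently proved the conifold gap for the smooth Fermat Calabi-Yau threefold hypersurfaces, their FJRW theories, and local $\P^2$. The proofs for hypersurfaces use mixed-spin-P fields or the logarithmic gauged linear sigma model.

This paper proves the three predictions for Clader's two models. We embed each of them as a torus-fixed part of a larger hybrid model whose invariants are polynomials in the Novikov variable. No new type of moduli space is needed. The main step is a formula for the derivatives of the hybrid potential in terms of these polynomials and only \emph{three} of the four periods. Exactly three periods are holomorphic at a conifold point, and this produces the gap.

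Several ideas are borrowed. Polynomiality of a master theory is the strategy of \cite{CGL1}, and the idea of matching the conifold pole with that of a point vertex is taken from \cite{CGYZ}. Adding affine coordinates to repair a degenerate equation, at the price of Hodge classes, is in the spirit of Gu\'er\'e \cite{Gu}; see also \cite{FL}. The organization of the localization formula follows \cite{Gi01,CGT}.

\subsection{Main result}

Let $(d,r)$ be $(3,2)$ or $(2,4)$, and put $N=dr$, so that $N-r=4$. Let $W_1,\dots,W_r$ be forms of degree $d$ that cut out a smooth threefold in $\P^{N-1}$. The narrow state space $\sH$ of the hybrid model has the basis
\[
\phi_{j+(k-1)r}=H^j1^{(k)}\qquad(0\le j<r,\quad 1\le k<d),
\]
with $\deg\phi_j=j$ and $(\phi_i,\phi_j)=d\,\delta_{i+j,3}$. Up to a factor $zq$, Clader's $I$-function is
\begin{equation}\label{I}
I=\sum_{\beta\ge0}q^{\beta+H/z}\,
\frac{\prod_{0<b\le\beta,\ b\equiv\beta+1\,(d)}\big((H+bz)/d\big)^N}{\prod_{b=1}^{\beta}(H+bz)^r}\,1^{(\beta+1)}
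=\sum_{j=0}^3I_j(q)\,z^{-j}\phi_j .
\end{equation}
Superscripts are read modulo $d$, and $1^{(d)}=0$ in $\sH$. Her theorem says that $zI/I_0$ is the small $J$-function at $t=I_1/I_0$. With $\theta=q\,\partial/\partial q$, the $I_j$ are a basis of solutions of
\begin{equation}\label{PF}
\Big[\prod_{k=0}^{d-2}(\theta-k)^r-d^{-N}q^d(\theta+1)^4\Big]\vp=0 .
\end{equation}
The singular points are the hybrid point $q=0$, the large-radius point $q=\infty$, and the \emph{conifold points}, which are the zeros of $\Delta=1-d^{-N}q^d$. The Yukawa coupling is $\sY=d\,q^{d-2}/\Delta$.

For $g\ge2$, let $\Theta_{g,\beta}$ be the hybrid invariant of genus $g$ and degree $\beta$ without insertions. It vanishes unless $\beta\equiv 2g-2 \bmod d$. Set
\[
\cF_g=I_0^{2-2g}\sum_{\beta\ge0}\Theta_{g,\beta}\,e^{\beta t},\qquad
\cR=\C\Big[q^{\pm1},\frac1\Delta,\frac{\theta^2t}{\theta t},\frac{\theta I_0}{I_0},\frac{\theta^2I_0}{I_0},\frac{\theta^3I_0}{I_0}\Big].
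\]
The solutions of (\ref{PF}) carry the symplectic form $\{I_i,I_j\}=(-1)^i\delta_{i+j,3}$. A \emph{frame} is a pair $\vp=(\vp_0,\vp_1)$ of independent solutions with $\{\vp_0,\vp_1\}=0$. For $f\in\cR$, we write $f[\vp]$ for the result of substituting $\vp$ for $(I_0,I_1)$. This is well-defined by Section \ref{periods}.

\begin{theorem}\label{main}
For either model and every $g\ge2$, the following hold.
\begin{enumerate}[(a)]
\item \emph{(Finite generation.)} $\cF_g\in\cR$.
\item \emph{(Feynman rule.)} For every frame $\vp$,
\[
\cF_g[\vp]=(V^{\vp}\cdot\omega^{\hyb})_{g,0}.
\]
The right side is the sum over stable graphs defined in Section \ref{rule}. It equals $\cF_g$ plus an explicit expression in the periods and the potentials of lower genus.
\item \emph{(Regularity at large radius.)} Let $\vp$ be the frame with $q\vp_0=1+O(q^{-d})$ and $\vp_1/\vp_0=\log q+O(q^{-d})$ as $q\to\infty$. Then $\vp_0^{2g-2}\cF_g[\vp]$ is a holomorphic function of $q^{-d}$ at $q=\infty$.
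\item \emph{(Conifold gap.)} Let $q_c$ be a conifold point. Let $\vp_0$ be a solution that is holomorphic and nonzero at $q_c$. Let $\vp_1$ be the vanishing period, scaled so that $\sY\vp_1/(\theta\vp_1)^3\to1$ at $q_c$. Then
\[
\cF_g[\vp]-\frac{B_{2g}}{2g(2g-2)}\,\vp_1^{2-2g}
\]
is holomorphic at $q_c$, where $B_{2g}$ is the Bernoulli number.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Properties (a)--(d) and the invariants of genus less than $g$ determine $\cF_g$ up to a polynomial $\sum_{0\le k\le(2g-2)/d}c_k\,q^{2g-2-dk}$. Hence all invariants of genus $g$ are determined by those of lower genus and the $\lfloor(2g-2)/d\rfloor+1$ invariants of degree at most $2g-2$.
\end{corollary}

We do not evaluate these remaining constants. In genus two there is one for the cubic model and there are two for the quadric model.

The argument also applies on the other side of the correspondence.

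\begin{theorem}\label{GW}
Let $X$ be a smooth Calabi-Yau threefold complete intersection in projective space, that is, $X_5$, $X_{2,4}$, $X_{3,3}$, $X_{2,2,3}$, or $X_{2,2,2,2}$. Then statements (a), (b), and (d) hold for the Gromov-Witten potentials of $X$, with $I$, $\Delta$, and $\sY$ as in Section \ref{CY}.
\end{theorem}

The case $X_5$ is due to the authors cited above.

\subsection{Organization of the paper}

Section \ref{background} collects the facts we need about hybrid classes and graph sums, and it states the Feynman rule. Section \ref{aux} constructs the auxiliary model and computes it by localization. Theorem \ref{main} and its corollary are proved in Section \ref{proof}, and Theorem \ref{GW} in Section \ref{CY}.

\section{Hybrid classes and graph sums}\label{background}

\subsection{Hybrid classes}\label{classes}

Let $B$ be the product of a projective space and an affine space. Let $\overline W$ be a form of degree $d$ in $x_1,\dots,x_N$ with coefficients in $H^0(B,\O(1))$, whose critical locus is $\{x=0\}$. Clader's models have $B=\P^{r-1}$ and $\overline W=\sum p_jW_j$.

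Given $\mathbf k\in\{1,\dots,d\}^n$, consider the moduli space of the following data:
\begin{itemize}
\item a stable map $f\colon C\to B$ of genus $g$ and degree $\beta$ from an orbifold curve;
\item a root $L^{\otimes d}\cong\omega_{\log}\otimes f^*\O(-1)$ with multiplicities $k_i \bmod d$ at the markings;
\item sections $s_1,\dots,s_N$ of $L$ that vanish at the markings.
\end{itemize}
The vanishing is automatic unless $k_i=d$, in which case the marking is \emph{broad}. The differential of $\overline W$ defines a cosection. By Serre duality it degenerates exactly when the curve maps to the critical locus, that is, when $s=0$. The construction of \cite{KL} therefore gives a virtual cycle supported on $\{s=0\}$; see \cite{Cl,CJR}. Let $\rho$ be the map from this locus to $\Mb_{g,n}(B,\beta)$, and put
\[
\Lambda_{g,\mathbf k,\beta}=\frac{d}{\deg\rho}\,\rho_*[\;\cdot\;]^{\mathrm{vir}}_{\mathrm{loc}} .
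\]
For Clader's models we write $\Lambda^{\hyb}$. Integrals against it are her correlators, the sign in her definition being trivial because $N$ is even. By Riemann-Roch,
\begin{equation}\label{dim}
\dim\Lambda^{\hyb}_{g,\mathbf k,\beta}=n-r\sum_i(k_i-1).
\end{equation}
Forgetting a marking with $k_i=1$ pulls back the fields, the obstruction theory, and the cosection. It therefore pulls back $\Lambda$, and the string, dilaton, and divisor equations follow.

\begin{lemma}\label{broad}
The class $\Lambda^{\hyb}$ vanishes if some marking is broad. It satisfies the splitting axiom, with state space $\sH$, along every boundary divisor that has a side of genus zero.
\end{lemma}

\begin{proof}
In (\ref{dim}), a broad marking contributes $-3$, and any marking with $k_i\ge2$ contributes a negative amount. Forget as many markings with $k_i=1$ as stability allows. At most two of them remain, so the class is pulled back from a class of negative dimension.

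Now let $C=C_1\cup C_2$ with node $x$ and with $C_2$ of genus zero. On $C_2$, each $p_js_i^d$ is a section of $\omega_{C_2}(x)$, hence zero. So $s$ vanishes on $C_2$ and at $x$. The fields and the cosection thus come from $C_1$, and $C_2$ contributes the Euler class of $H^1(C_2,L)^{\oplus N}$. This is the splitting axiom when $x$ is narrow. When $x$ is broad, the class of $C_1$ is zero.
\end{proof}

Consequently the genus-zero axioms hold, and so does the comparison of descendants with ancestors in all genera \cite[Appendix 2]{CG}. They continue to hold after twisting by multiplicative characteristic classes of the Hodge bundle $\E$ and of $R\pi_*f^*\O(1)$. We use no other splitting property of $\Lambda^{\hyb}$.

\subsection{Graph sums}\label{graphs}

Let $\K=\C((q))(\log q)$. Let $\mathsf V$ be a vector space with a nondegenerate symmetric form, and let $\sC\in\mathsf V\otimes\mathsf V$ be the inverse form. The module $\mathsf V\otimes\K[[z]]$ has the pairing
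\[
\langle a,b\rangle=(a(-z),b(z)).
\]
A \emph{bivector} is an element of $\mathsf V\otimes\mathsf V\otimes\K[[z,w]]$ that is invariant under exchanging the two factors together with the two variables. Any statement that a series in $z$ and $w$ is holomorphic, is bounded, or lies in a given ring is meant coefficient by coefficient.

A \emph{theory} $\omega$ is a collection of symmetric $\K$-multilinear forms $\omega_{g,n}$ on $\mathsf V\otimes\K[[z]]$, for $2g-2+n>0$, that vanish when the total power of $z$ exceeds $3g-3+n$. In geometric theories, \emph{the variable $z$ in an insertion stands for $-\psi$}. For a bivector $V$, the theory $V\cdot\omega$ is the sum over connected stable graphs $\Gamma$, weighted by $1/|\mathrm{Aut}\,\Gamma|$, with $\omega$ at the vertices and $V$ on the edges. These sums are finite, and
\[
U\cdot(V\cdot\omega)=(U+V)\cdot\omega .
\]

Say that a bivector $U$ is \emph{adapted} to a vector $E$ if applying $\langle E,\cdot\rangle$ to the second factor of $\sC+(z+w)U$ gives $E(z)$.

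\begin{lemma}\label{adapted}
Suppose that $\langle E_i,E_j\rangle=0$ and $\langle E_i,f_j\rangle=\delta_{ij}$ for $i,j\in\{0,1\}$. Put
\[
D_i(z,w)=\frac{E_i(z)-E_i(-w)}{z+w},\qquad c_{ij}(z,w)=(E_i(-z),D_j(z,w)).
\]
Then
\begin{equation}\label{U}
U=\sum_i\big(D_i(z,w)\otimes f_i(w)+f_i(z)\otimes D_i(w,z)\big)-\sum_{i,j}c_{ij}\,f_i(z)\otimes f_j(w)
\end{equation}
is a bivector adapted to $E_0$ and $E_1$. If $\cI$ is the span of $E_0$ and $E_1$, then the difference of two adapted bivectors has both factors in $\cI^\perp$.
\end{lemma}

\begin{proof}
Isotropy gives $c_{ij}=-(E_i(-z),E_j(-w))/(z+w)$, so $c_{ij}(z,w)=c_{ji}(w,z)$ and $U$ is symmetric. When we contract $U$ with $E_j$, the second and third terms cancel, and $D_j(z,w)$ remains. Contracting $\sC$ gives $E_j(-w)$, so $U$ is adapted. The difference of two adapted bivectors is symmetric and contracts to zero with $E_0$ and $E_1$.
\end{proof}

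\subsection{Periods}\label{periods}

Let $\cN=\sH\otimes\K[[z]]$, graded by $\deg z=1$. Put $\Omega=I_0\phi_0$ and $P=z\theta+(\theta t)\,H\!*$, where $*$ is the quantum product at $t$. Let $\Psi^{\hyb}=1+O(z^{-1})$ be the fundamental solution at $t$. It is a degree-preserving isometry with $\Psi^{\hyb}P=z\theta\Psi^{\hyb}$, and Clader's theorem says that $\Psi^{\hyb}\Omega=I$.

For reasons of degree, $\langle\Omega,P^j\Omega\rangle=0$ when $j<3$. We also have
\[
\langle a,Pb\rangle-\langle Pa,b\rangle=z\theta\langle a,b\rangle .
\]
Together with (\ref{PF}), this gives a first-order equation for $\langle\Omega,P^3\Omega\rangle$. Solving it and comparing leading terms, we find
\[
\langle\Omega,P^3\Omega\rangle=\langle P\Omega,P^2\Omega\rangle=\sY .
\]
Hence $\Omega,\dots,P^3\Omega$ is a basis of $\cN$. Its Gram matrix is antitriangular and invertible over $\C[q^{\pm1},\Delta^{-1},z]$. Written in this basis, the identity $\{I_0,I_1\}=0$ expresses $\theta^3t/\theta t$ as an element of $\cR$. So $\cR$ is closed under $\theta$, as in \cite{YY}.

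The functions $q\vp$ solve the hypergeometric equation of the threefold in the variable $q^{-d}$. We use two facts about this equation, both found in \cite{BH}.

First, its differential Galois group is the connected group $\mathrm{Sp}_4(\C)$, and hence so is that of (\ref{PF}) over $\C(q)$. This group is transitive on frames. Thus $f\mapsto f[\vp]$ is induced by a differential automorphism of the field generated by the solutions, and the invariants of all such automorphisms are the rational functions.

Second, the exponents at a conifold point are $0,1,1,2$, and the local monodromy $\gamma$ is a transvection. The \emph{vanishing period} $\vp_1$ spans the image of $\gamma-1$ and has a simple zero. The holomorphic solutions form the three-dimensional space $\vp_1^\perp$, and their orders of vanishing are $0$, $1$, and $2$.

\subsection{The Feynman rule}\label{rule}

Let $\omega^{\hyb}_{g,n}$ be $I_0^{2-2g-n}$ times the ancestor correlator of the hybrid model at $t$. This is a theory on $\cN$ with $\omega^{\hyb}_{g,0}=\cF_g$. The dilaton and divisor equations give
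\begin{equation}\label{dil}
\omega^{\hyb}_{g,n+1}(\,\cdot\,,z\Omega)=(2-2g-n)\,\omega^{\hyb}_{g,n},\qquad
\omega^{\hyb}_{g,1}(P\Omega)=\theta\cF_g\quad(g\ge2).
\end{equation}

Define functionals $\ell_\vp$ on $\cN$, depending linearly on a solution $\vp$, by
\begin{equation}\label{ell}
\Psi^{\hyb}(b)=\sum_j\ell_{I_j}(b)\,z^{-j}\phi_j .
\end{equation}
Thus $\ell_\vp(P^j\Omega)=(z\theta)^j\vp$. Given independent solutions $\vp_0,\dots,\vp_k$, let $e_k$ be the unique vector such that $\langle e_k,\cdot\rangle$ is a $\K((z))$-linear combination of $\ell_{\vp_0},\dots,\ell_{\vp_k}$ and
\begin{equation}\label{ek}
\langle e_k,P^j\Omega\rangle=\delta_{jk}\qquad(0\le j\le k).
\end{equation}
It lies in $\cN$ and is homogeneous of degree $3-k$. For example,
\begin{equation}\label{e23}
e_3=\frac{\Omega}{\sY},\qquad
e_2=\frac1{\sY}\Big(P-z\frac{\theta I_1}{I_1}\Big)\Omega\quad\text{if }(\vp_0,\vp_1,\vp_2)=(I_0,I_1,I_3).
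\end{equation}
Indeed, both vectors satisfy (\ref{ek}). The second is killed by $\ell_{I_1}$, so pairing with it does not involve $\ell_{I_2}$.

Since $\Psi^{\hyb}$ is an isometry, the vectors dual to $\ell_\vp$ and $\ell_{\vp'}$ pair to a multiple of $\{\vp,\vp'\}$. For a frame $\vp$, Lemma \ref{adapted} therefore applies to $e_0$, $e_1$, and
\begin{equation}\label{f}
f_0=\Omega,\qquad f_1=P\Omega-\langle e_0,P\Omega\rangle\,\Omega .
\end{equation}
The \emph{propagator} $V^\vp$ is the resulting bivector (\ref{U}). It is homogeneous of degree $2$. For $\vp=(I_0,I_1)$, the vectors $e_0$ and $e_1$ are $\K$-multiples of $\phi_3$ and $\phi_2$, so $V^\vp=0$.

\begin{remark}
This is the Feynman rule in the form given by Givental's quantization. Let $\mathbb U$ be a constant graded symplectic transformation that replaces $(I_0,I_1)$ by $\vp$. Factor $\mathbb U\Psi^{\hyb}=\Psi'R^{-1}$ with $\Psi'=1+O(z^{-1})$ and $R$ polynomial in $z$. Then $e_0$ and $e_1$ are multiples of $R\phi_3$ and $R\phi_2$, so the usual edge term $((R\otimes R)\sC-\sC)/(z+w)$ is adapted to them. It has degree $2$, and hence equals $V^\vp$ by Lemma \ref{adapted}. For the relation with the original form of the rule, see \cite{CGL2}.
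\end{remark}

\section{Quantum theory for an auxiliary Landau-Ginzburg model}\label{aux}

\subsection{The model}

Fix $m\ge1$ and put $M=m+N-1$. Let $B=\P^{r+m-1}\times\A^M$, with homogeneous coordinates $p_1,\dots,p_r,u_1,\dots,u_m$ and affine coordinates $y_2,\dots,y_{m+N}$. Define
\[
\overline W=\sum_{j=1}^rp_jW_j(x)+\sum_{j=1}^m\sum_{i=1}^Nu_j\,y_{i+j}\,x_i^d .
\]
The critical locus is $\{x=0\}$. Indeed, the derivatives in $y$ say that the product of the polynomials $\sum u_j\xi^j$ and $\sum x_i^d\xi^i$ is zero, so $x=0$ or $u=0$. If $u=0$, then $p\neq0$, and smoothness of the threefold gives $x=0$. So Section \ref{classes} applies.

The torus $\C^*$ acts with weight $\lambda$ on $u$ and weight $-\lambda$ on $y$, and it preserves $\overline W$. Thus $\Lambda$ is an equivariant class on $\Mb_{g,n}(\P^{r+m-1},\beta)\times\A^M$. To define invariants, we restrict it to the origin of $\A^M$, multiply by $(-1)^{Mg}$, integrate equivariantly, and set $\lambda=1$. Let $\omega_{g,n}$ be the resulting ancestor correlators, summed over $\beta$ with weight $q^\beta$. Give the insertion $z^aH^j1^{(k)}$ the degree $a+j+r(k-1)$.

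\begin{lemma}\label{poly}
The coefficient of $q^\beta$ in $\omega_{g,n}(a_1,\dots,a_n)$ vanishes unless
\[
m(\beta-2g+1)\le\sum_i(\deg a_i-1)+(N-1)g .
\]
In particular, $\omega_{g,n}$ is a polynomial in $q$.
\end{lemma}

\begin{proof}
By Riemann-Roch, the restricted class has dimension
\[
m(\beta+1-g)-Mg+n-r\sum_i(k_i-1).
\]
It lives on a proper stack, so the integral is a polynomial in $\lambda$. It therefore vanishes when the integrand has smaller degree.
\end{proof}

\subsection{Localization}\label{loc}

The fixed locus of $B$ consists of $\P_0=\{u=y=0\}\cong\P^{r-1}$ and $\P_1=\{p=y=0\}\cong\P^{m-1}$. By \cite[Section 3]{CKL}, a cosection-localized virtual cycle is the pushforward of the localized cycle of the fixed locus divided by the Euler class of the virtual normal bundle. The normal bundles here are built from pushforwards of line bundles and from cotangent lines, so they have the global resolutions required there.

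A fixed curve consists of \emph{vertices}, which map to $\P_0$ or $\P_1$, and \emph{edges}, which are totally ramified covers of lines from $\P_0$ to $\P_1$. Over $\P_1$ the weight of $L$ at a special point is nonzero. On an edge, $L$ has negative degree. It has an invariant meromorphic section only if the end over $\P_0$ is a broad special point, and that section is regular there and has a pole at the other end. So the cohomology of $L$ on an edge has no invariant part. It follows that invariant fields live on the vertices over $\P_0$ and vanish at their special points. There the cosection is that of $\sum p_jW_j$.

A graph with a broad special point over $\P_0$ contributes zero. On a stable vertex this is Lemma \ref{broad}. Otherwise the point adds $N$ copies of the fiber of $L$ to the fixed obstruction, and their Euler class $(H/d)^N$ is zero on $\P_0$.

At all other nodes, the normalization sequence splits the contribution in the usual way. The roots with prescribed multiplicities at the nodes form a proportion $d^{-b_1}$ of all roots, where $b_1$ is the Betti number of the graph. The total factor $d^{1-b_1}$ distributes as $d$ for each piece of the curve and $d^{-1}$ for each node.

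We thus obtain a graph sum of the standard form, on the state space
\[
\sM=\sH\oplus\sH^1,\qquad\sH^1=\bigoplus_{k=1}^dH^*(\P_1)\,1^{(k)} .
\]
A basis of $\sM$ is given by the classes $H^j1^{(k)}$ with $j<r+m$ when $k<d$, and $j<m$ when $k=d$. All of them have degree at most $m+3$. The unit is $1=1^{(1)}$. The pairing between sectors $k$ and $d-k$ is $d\int_{\P^{r+m-1}}ab$, and on the sector $d$ it is $d\int_{\P^{r+m-1}}ab\,(H/d)^N$. The vertices over $\P_0$ carry the class
\begin{equation}\label{twist}
\Lambda^{\hyb}\cdot c(\E)^M\,c(-R\pi_*f^*\O(1))^m ,
\end{equation}
and the pairing on the summand $\sH$ is the original one twisted by $(1+H)^{-m}$. The vertices over $\P_1$ carry the theory of roots over $\Mb_{g,n}(\P_1,\beta)$, twisted by invertible multiplicative classes.

The proof of Lemma \ref{broad} also shows that the auxiliary model satisfies the splitting axiom in genus zero, with state space $\sM$. Here one uses that broad insertions supported on $\P_0$ give zero and that $H^N$ is invertible on $\P_1$. For dual bases $\varphi_\alpha$, $\varphi^\alpha$ of $\sM$, put
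\[
S(b)=b+\sum_{\beta>0}\sum_\alpha q^\beta\Big\langle b,\frac{\varphi_\alpha}{z-\psi}\Big\rangle_{0,2,\beta}\varphi^\alpha .
\]
Each coefficient of $q^\beta$ is rational in $z$, and we expand it at $z=0$. Let $S_\tau=S^0_\tau\oplus S^1_\tau$ be the analogous operator for the two vertex theories, with background $\tau$.

\begin{proposition}\label{decomp}
There are a point $\tau\in q\,\sM[[q]]$ and an isometry $\Phi\in\mathrm{End}(\sM)[[q,z]]$, equal to the identity at $q=0$, such that $S=S_\tau\Phi$ and
\[
\omega_{g,n}=\big(V\cdot(\omega^0\oplus\omega^1)\big)_{g,n}\circ\Phi^{\otimes n},\qquad
V=\frac{(\Phi\otimes\Phi)\sC-\sC}{z+w}.
\]
Here $\omega^0$ and $\omega^1$ are the ancestor theories of the vertices at $\tau$, with arbitrarily many further ancestor insertions of $z(\Phi(1)-1)$.
\end{proposition}

\begin{proof}
This is the argument of \cite{Gi01,CGT}. Stabilize a localization graph, ignoring degrees. The parts that are contracted are of three kinds:
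\begin{itemize}
\item trees without markings, which sum to an insertion $\mathbf t(z)$;
\item chains ending at a marking $b$, which together with $b$ itself sum to an insertion $x_b(z)$;
\item chains joining two surviving vertices, which sum to a bivector $Q$.
\end{itemize}
Hence $\omega$ is a sum over stable graphs with legs $x_b$ and edges $Q$, whose vertices are descendant correlators with background $\mathbf t$.

By the genus-zero axioms, the two-point operator with background $\mathbf t$ equals $S_\tau$ for some primary point $\tau$. Write $\bar x=[S_\tau^{-1}x]_+$ for the part of $S_\tau^{-1}x$ with nonnegative powers of $z$. Then
\begin{equation}\label{two}
x(z)+\sum_\alpha\Big\langle\!\!\Big\langle x,\frac{\varphi_\alpha}{z-\psi}\Big\rangle\!\!\Big\rangle_{0,2}^{\mathbf t}\varphi^\alpha=S_\tau\bar x .
\end{equation}
The ancestor-descendant comparison with background $\mathbf t$ turns a descendant insertion $x$ into the ancestor insertion $\bar x$. The same comparison with background $\tau$ then identifies the ancestor theory at $\mathbf t$ with the ancestor theory at $\tau$, translated by $\overline{z1+\mathbf t}-z1$. So the stated formula holds with $\Phi(b)=\overline{x_b}$, with edge term $\overline Q$, and with this translation.

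It remains to identify these three objects, which we do by localization in genus zero. Two-point functions and (\ref{two}) give $S=S_\tau\Phi$. One-point functions give $[zS(1)]_+=z1+\mathbf t$, so $\overline{z1+\mathbf t}=z\Phi(1)$. Finally, by WDVV, the two-point function with descendants at both markings, including its unstable term, is $(S\otimes S)\sC/(z+w)$. Separate the graphs according to whether the two markings lie on the same vertex, and use (\ref{two}):
\[
\frac{(S\otimes S)\sC}{z+w}=\frac{(S_\tau\otimes S_\tau)\sC}{z+w}+(S_\tau\otimes S_\tau)\overline Q .
\]
Thus $\overline Q=V$. Since $\overline Q$ has no pole at $z+w=0$, the map $\Phi$ is an isometry.
\end{proof}

Put $\cM=\sM\otimes\K[[z]]$. From now on we use $\Phi$ to identify $\cM$ with the orthogonal sum of $\cM^0=\sH\otimes\K[[z]]$ and $\cM^1=\sH^1\otimes\K[[z]]$. The \emph{coefficients} of an element of $\cM$ always refer to the constant basis $H^j1^{(k)}$, before $\Phi$ is applied.

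\subsection{Genus zero}

On $\cM$ let $P=z\theta+H*$, so that $q^{H/z}S(Pb)=z\theta\,(q^{H/z}S(b))$.

\begin{lemma}\label{J}
We have
\begin{equation}\label{Jaux}
S(1)=\sum_{\beta\ge0}q^{\beta}\,
\frac{\prod_{0<b\le\beta,\ b\equiv\beta+1\,(d)}\big((H+bz)/d\big)^N}{\prod_{b=1}^{\beta}(H+bz)^r(H+1+bz)^m}\,1^{(\beta+1)} .
\end{equation}
\end{lemma}

\begin{proof}
In genus zero the fields vanish and $\E=0$. So $\Lambda$ is the Euler class of the obstruction bundle of the fields, and it does not involve $\overline W$. This is the situation of \cite[Sections 5.2--5.3]{Cl}. There, quantum Riemann-Roch and the hypergeometric modification of \cite{CCIT} give the following statement. If the degree-$\beta$ term of the small $J$-function of the base is placed in the sector $\beta+1$ and multiplied by $\prod_{0\le b\le\beta,\ b\equiv\beta+1}((H+bz)/d)^N$, then the resulting series lies on the Lagrangian cone. That argument uses only the Gromov-Witten axioms for the base, so it applies equivariantly to $\P^{r+m-1}$. The factor with $b=0$ is absorbed into $1^{(d)}$, because our fields vanish at broad markings. The right side of (\ref{Jaux}) is $1+O(z^{-2})$ at $z=\infty$, so it equals $S(1)$.
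\end{proof}

For each basis element $H^j1^{(k+1)}$ of $\sM$, put
\[
b_{k,j}=q^{-k}(P-kz)^j\prod_{b=0}^{k-1}(P-bz)^r(P+1-bz)^m\cdot1 .
\]

\begin{lemma}\label{cyclic}
\begin{enumerate}[(a)]
\item Every element of $\sM$ is a $\C[q^{\pm1},z]$-linear combination of the vectors $P^j1$. Modulo $z$, the characteristic polynomial of $P$ is $P^4((P+1)^{dm}-d^{-N}q^d)$.
\item For large $m$, we have $H^j1^{(k+1)}=b_{k,j}$ when $k<d-1$, and
\[
H^j1^{(d)}=b_{d-1,j}-d^{-N}q\,h_j(P+z)\,1,
\]
where $h_j(\xi)$ is the polynomial part of $\xi^{j+4}/(\xi+1)^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{Jaux}),
\[
S(b_{k,j})=\sum_{\beta\ge0}q^\beta(H+\beta z)^j\,
\frac{\prod_{0<b\le\beta+k,\ b\equiv\beta+k+1}((H+bz)/d)^N}{\prod_{b=1}^\beta(H+bz)^r(H+1+bz)^m}\,1^{(\beta+k+1)},
\]
and $b_{k,j}$ is the polynomial part of this series at $z=\infty$. The term $\beta=0$ is $H^j1^{(k+1)}$. The polynomial part of the term $q^\beta$ has degree smaller by at least $m\beta$. So the $b_{k,j}$ are related to the basis by a unitriangular matrix over $\C[q,z]$. The series (\ref{Jaux}) also gives the relation
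\[
\Big[\prod_{k=0}^{d-2}(P-kz)^r\prod_{k=0}^{d-1}(P+1-kz)^m-d^{-N}q^d(P+z)^4\Big]1=0,
\]
whose order is $4+dm=\dim\sM$. This proves (a).

The term $q^\beta$ above has degree $j+N\lfloor(\beta+k)/d\rfloor-(r+m)\beta$ in $z$. For large $m$ and $\beta\ge1$, this is negative unless $\beta=1$ and $k=d-1$. That term is $d^{-N}q\,(H+z)^{j+4}/(H+z+1)^m$, which proves (b).
\end{proof}

\subsection{The hybrid summand}

We grade $\cM^0$ in the same way as $\cN$, and we write ``$+\cdots$'' for terms of higher degree. Let
\[
G(\xi,z)=-m\sum_{k\ge0}\frac{B_k(1)}{k!}\,z^{k-1}\partial_\xi^{\,k-1}\log(1+\xi),
\]
where $B_k(\cdot)$ is the Bernoulli polynomial and $\partial_\xi^{-1}=\int_0^\xi$. Every term of $G$ has positive total degree in $\xi$ and $z$, and
\[
G(\xi,z)-G(\xi-z,z)=G(\xi,z)+G(\xi,-z)=-m\log(1+\xi).
\]
By the second identity, $\Psi=e^{G(H,z)}q^{H/z}S^0_\tau$ is an isometry from $\cM^0$ into $\sH\otimes\K((z))$ with its original pairing. Extend it by zero on $\cM^1$. The first identity and (\ref{Jaux}) give
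\begin{equation}\label{Psi}
\Psi(P^j1)=(z\theta)^j\,e^{G(z\theta,z)}I .
\end{equation}

\begin{lemma}\label{leading}
We have $\Psi=\Psi^{\hyb}+\cdots$, and the component of $P^j1$ in $\cM^0$ is $P^j\Omega+\cdots$. For homogeneous $a_i$, the correlator $\omega^0_{g,n}(a_1,\dots,a_n)$ vanishes if $\sum(\deg a_i-1)>0$. It equals $\omega^{\hyb}_{g,n}(a_1,\dots,a_n)$ if this sum is zero.
\end{lemma}

\begin{proof}
The twist in (\ref{twist}) is $1$ plus classes of positive degree. By (\ref{dim}), a twisted correlator vanishes if $\sum(\deg a_i-1)>0$, and it equals the untwisted one if the sum is zero.

Let $\tau_0$ be the coefficient of $\phi_0$ in $\tau$. By the string equation and the previous paragraph, neither $e^{-\tau_0/z}S^0_\tau$ nor its inverse lowers degrees. The restriction of (\ref{Jaux}) to $\P_0$ is $q^{-H/z}I+\cdots$. Hence the component of $e^{\tau_0/z}\Phi(1)$ in $\sH$ has no terms of negative degree. Looking at the lowest power of $q$ in $\tau_0$, we conclude that $\tau_0=0$.

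It follows that the leading part of $\Psi$ is the hybrid fundamental solution at the degree-one part of $H\log q+\tau$. It sends the degree-zero part of $\Phi(1)$ to $I$. So this point is $tH$, and that part of $\Phi(1)$ is $\Omega$. With (\ref{Psi}), this proves the first sentence of the lemma.

The additional insertions in $\omega^0$, namely $\tau$ and $z(\Phi(1)-1)$, have degree at least one. This gives the vanishing. In the case of equality only their degree-one parts contribute, and the dilaton equation sums the insertions of $z(I_0-1)\phi_0$ to the factor $I_0^{2-2g-n}$.
\end{proof}

\section{Proof of the mirror theorem in higher genus}\label{proof}

\subsection{Recovering the hybrid theory}

We repeat the construction of Section \ref{rule} in $\cM$, replacing $\Psi^{\hyb}$ by $\Psi$ and $\Omega$ by $1$. By (\ref{Psi}), the functionals (\ref{ell}) now satisfy
\[
\ell_\vp(P^j1)=(z\theta)^j\widetilde\vp,\qquad\widetilde\vp=e^{G(z\theta,z)}\vp,
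\]
and $e^{G(z\theta,z)}\in1+z\,\C[\theta][[z]]$. Let $E_k$ be the vector defined by the analogue of (\ref{ek}). If $\mathbf v$ is the column $(\widetilde\vp_0,\dots,\widetilde\vp_k)$, Cramer's rule gives
\begin{equation}\label{Ek}
\langle E_k,P^j1\rangle=z^{j-k}\,\frac{\det(\mathbf v,\theta\mathbf v,\dots,\theta^{k-1}\mathbf v,\theta^j\mathbf v)}{\det(\mathbf v,\theta\mathbf v,\dots,\theta^{k}\mathbf v)} .
\end{equation}
By Lemma \ref{cyclic}(a), $E_k$ lies in $\cM$. Its coefficients are polynomials in $q^{\pm1}$, the derivatives of $\vp_0,\dots,\vp_k$, and the inverse of the Wronskian of these solutions. On the other hand, $\ell_\vp$ vanishes on $\cM^1$. So $E_k\in\cM^0$, and $E_k=e_k+\cdots$ by Lemma \ref{leading}.

For a frame $\vp$, the vectors $E_0$ and $E_1$ span an isotropic submodule $\cI$, because $\Psi$ is an isometry. Define $f_0,f_1\in\cM$ as in (\ref{f}). Let $U^\vp$ be the bivector (\ref{U}), computed in the constant basis of $\cM$.

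\begin{proposition}\label{key}
Let $g\ge2$, and let $b=b_1+\cdots\in\cM^0$ with $\deg b_1=1$. Then
\begin{align}
(U^\vp\cdot\omega)_{g,1}(b)&=(V^\vp\cdot\omega^{\hyb})_{g,1}(b_1),\label{key1}\\
(U^\vp\cdot\omega)_{g,0}&=(V^\vp\cdot\omega^{\hyb})_{g,0}+(V^1\cdot\omega^1)_{g,0},\label{key0}
\end{align}
where $V^1$ is the component of $U^\vp+V$ with both factors in $\cM^1$.
\end{proposition}

\begin{proof}
By Proposition \ref{decomp}, $U^\vp\cdot\omega=(U^\vp+V)\cdot(\omega^0\oplus\omega^1)$. The formula for $V$ shows that $U^\vp+V$ is adapted to $E_0$ and $E_1$ as a bivector on $\cM^0\oplus\cM^1$. So is the bivector $U^0$ given by (\ref{U}) inside $\cM^0$, using the components of $f_0$ and $f_1$ there. By Lemma \ref{leading}, $U^0=V^\vp+\cdots$.

By Lemma \ref{adapted}, $U'=U^\vp+V-U^0$ has both factors in $\cI^\perp$. Since $\cI$ is an isotropic summand of rank two in the rank-four module $\cM^0$, we have $\cI^\perp=\cI\oplus\cM^1$. Every element of $\cI$ has degree at least two.

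Label each vertex of a graph by $\omega^0$ or $\omega^1$, and each edge by $U^0$ or $U'$. Add up $\deg-1$ over all insertions at the $\omega^0$-vertices. The leg and each $U^0$-edge contribute at least zero, with equality only for their leading parts. Each end of a $U'$-edge at such a vertex contributes at least one. By Lemma \ref{leading}, a term vanishes if the total is positive.

Since the graph is connected, a nonzero term with an $\omega^0$-vertex therefore has only $\omega^0$-vertices and $U^0$-edges. It is a term of $V^\vp\cdot\omega^{\hyb}$. The remaining graphs have only $\omega^1$-vertices, and they occur only when there is no leg.
\end{proof}

\subsection{Finite generation and the Feynman rule}

Take $b=zE_3$ in (\ref{key1}), so that $b_1=z\Omega/\sY$ by (\ref{e23}). A trivalent vertex of genus zero carrying this leg vanishes. Applying (\ref{dil}) at all other vertices, we obtain
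\begin{equation}\label{formula}
(2-2g)\,(V^\vp\cdot\omega^{\hyb})_{g,0}=\sY\,(U^\vp\cdot\omega)_{g,1}(zE_3).
\end{equation}
The vector $E_3$ does not depend on the choice of solutions. By (\ref{PF}) and (\ref{Ek}), its coefficients lie in $\C[q^{\pm1},\Delta^{-1}]$.

Let $\vp=(I_0,I_1)$. By (\ref{Ek}), the coefficients of $E_0$ and $E_1$ are polynomials in $q^{\pm1}$, the $\theta^jI_0/I_0$, and the $\theta^jt/\theta t$. So $U^\vp$ has coefficients in $\cR$. By Lemma \ref{poly}, the right side of (\ref{formula}) lies in $\cR$. The left side is $(2-2g)\cF_g$, which proves part (a) of Theorem \ref{main}.

For any other frame, the right side of (\ref{formula}) is obtained from this one by substitution. This proves part (b).

\subsection{The large-radius point}

Let $\vp$ be the frame in (c), and take $m$ large compared with $g$. Extend $\vp$ to a basis of solutions with $q\vp_k=(\log q)^k+o(1)$. Up to terms of order $q^{-d}\log^3q$, the series $q\widetilde\vp_0,\dots,q\widetilde\vp_k$ span the polynomials in $\log q$ of degree at most $k$. These polynomials are killed by $\theta^j$ for $j>k$. Since $(z\theta+z)\widetilde\vp=q^{-1}z\theta(q\widetilde\vp)$, equation (\ref{Ek}) gives
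\[
\langle E_k,(P+z)^j1\rangle=\delta_{jk}+O(q^{-1})\qquad(q\to\infty).
\]
By Lemma \ref{cyclic}(b), the pairing of $E_k$ with each constant basis element is a complex multiple of $q$ plus a bounded term. Therefore
\[
E_k=q\,\nu_k+O(1),\qquad\text{with $\nu_k\in\sM$ independent of $z$.}
\]
The leading term cancels in $D_i$, so $D_i=O(1)$ and $c_{ij}=O(q)$. Moreover, $f_0$ and $f_1$ are bounded combinations of $1$ and $H$.

Call an insertion \emph{large} if it is not known to lie in the span of $1$ and $H$. Basis elements of $\sM$ have degree at most $m+3$, while the powers of $z$ and the number of insertions are bounded in terms of $g$. By Lemma \ref{poly}, for large $m$, a vertex of genus $g_v$ with $l_v$ large insertions has degree at most $2g_v-1+l_v$ in $q$.

Each term of (\ref{U}) either has one large factor and a bounded coefficient, or has no large factor and a coefficient $O(q)$. The leg $zE_3$ is large and has coefficients $O(q)$. So a graph $\Gamma$ in $(U^\vp\cdot\omega)_{g,1}(zE_3)$ grows with exponent at most
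\[
\sum_v(2g_v-1)+\#\{\text{edges}\}+2=2g+1-b_1(\Gamma).
\]
Since $\sY=O(q^{-2})$, equation (\ref{formula}) gives $\cF_g[\vp]=O(q^{2g-1})$.

The last power of $q$ is removed by the selection rule. The generators of $\cR$ other than $q^{\pm1}$ are series in $q^d$, and $\cF_g\in q^{2g-2}\C((q^d))$. Hence $q^{2-2g}\cF_g$ is a polynomial in $q^{\pm d}$ and those generators. After substitution it is a meromorphic function of $q^{-d}$ at infinity. It is $O(q)$ and $d\ge2$, so it is holomorphic. This proves part (c).

\subsection{The conifold point}

We now take $m=1$. Continue all functions along a fixed path from a neighborhood of $0$ to a neighborhood of $q_c$. Put $a=q/q_c-1$, and let $\O$ be the ring of holomorphic germs at $a=0$. Let $\vp$ be the frame in (d).

\subsubsection{The gap}

Apply (\ref{key1}) to the frame $(I_0,I_1)$, with $b$ equal to the vector $E_2$ for the solutions $(I_0,I_1,I_3)$. By (\ref{dil}) and (\ref{e23}), the right side is $\sY^{-1}I_1^{2-2g}\,\theta(I_1^{2g-2}\cF_g)$. Now apply an element of the Galois group that sends $(I_0,I_1)$ to $\vp$, and let $\vp_2$ be the image of $I_3$. We obtain
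\begin{equation}\label{gap}
\theta\big(\vp_1^{2g-2}\cF_g[\vp]\big)=\sY\,\vp_1^{2g-2}\,(U^\vp\cdot\omega)_{g,1}(E_2),
\end{equation}
where $E_0,E_1,E_2$ are now formed from $\vp_0,\vp_1,\vp_2$.

These three solutions span $\vp_1^\perp$, so they are holomorphic at $q_c$. The orders of vanishing in this space are $0,1,2$, so the three Wronskians in (\ref{Ek}) are units of $\O$. Hence $E_0$, $E_1$, $E_2$, and $U^\vp$ have coefficients in $\O$. Since $\omega$ is polynomial and $\sY$ has a simple pole, the right side of (\ref{gap}) is $O(a^{2g-3})$. Integrating, we find a constant $c_g$ with
\begin{equation}\label{cg}
\cF_g[\vp]-c_g\,\vp_1^{2-2g}\in\O .
\end{equation}

\subsubsection{The point vertices}

The left side of (\ref{key0}) lies in $\O$. So $-c_g\vp_1^{2-2g}$ is the leading term of $(V^1\cdot\omega^1)_{g,0}$, which we now compute.

Since $m=1$, the locus $\P_1$ is a point, and its vertex theory is a cohomological field theory with unit. Its algebra at the origin is $\Z_d$-graded, with one-dimensional pieces and nonzero structure constants, so it is semisimple. The Givental-Teleman theorem \cite{Gi01,Te} then gives an orthonormal basis $v_0,\dots,v_{d-1}$ of $\cM^1$ with $Pv_i=a_iv_i$ for functions $a_i(q)$. It also states that $\omega^1$ is obtained, by the bivector $(\sC-\sum v_i\otimes v_i)/(z+w)$ on $\cM^1$, from the direct sum of $d$ theories of rank one. Put $\chi_i=\langle v_i,\cdot\rangle$ and $\sigma_i(z)=\chi_i(1)$. The $i$th theory assigns to $z^{j_1}v_i,\dots,z^{j_n}v_i$ the value
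\begin{equation}\label{KdV}
\sigma_i(0)^{2-2g-n}\sum_{l\ge0}\frac1{l!}\int_{\Mb_{g,n+l}}\prod_{k=1}^n(-\psi_k)^{j_k}\prod_{k=n+1}^{n+l}\psi_k\Big(1-\frac{\sigma_i(-\psi_k)}{\sigma_i(0)}\Big).
\end{equation}
Thus $(V^1\cdot\omega^1)_{g,0}$ is a graph sum with vertices (\ref{KdV}) and edges
\begin{equation}\label{edge}
\frac{(\chi_i\otimes\chi_j)\,\sC'-\delta_{ij}}{z+w},\qquad\sC'=\sC+(z+w)U^\vp,
\end{equation}
where $\sC$ now refers to the constant basis of $\cM$.

The operator $P$ is nilpotent modulo $z$ on $\cM^0$. By Lemma \ref{cyclic}(a), we may therefore number the $v_i$ so that $a_i=\zeta^iq/q_c-1$, where $\zeta$ is a primitive $d$th root of unity. In particular $a_0=a$.

\begin{lemma}\label{vertex}
The edge terms (\ref{edge}) lie in $\O$, and so do the vertices (\ref{KdV}) with $i\ne0$. If $\vp_1=\kappa a+O(a^2)$, then
\[
\sigma_0(0)^2=-\frac{\kappa^2}{a^4}\big(1+O(a)\big),\qquad
\frac{\sigma_0(z)}{\sigma_0(0)}=\sum_{k\ge0}(2k+1)!!\,\frac{z^k}{a^{2k}}\big(1+O(a)\big).
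\]
\end{lemma}

\begin{proof}
The functionals satisfy
\begin{equation}\label{chi}
\chi_i(Pb)=(a_i+z\theta)\chi_i(b).
\end{equation}
Wherever $a_i$ is a simple eigenvalue of $P$ modulo $z$, this equation is solved order by order in $z$, by linear algebra and one integration. There it has a holomorphic solution that is nonzero modulo $z$, and every solution is a $\C[[z]]$-multiple of that one. The same recursion shows that the $\chi_i$ converge near $q=0$ and continue along our path.

For $i\neq0$, the eigenvalue $a_i$ is simple at $a=0$. So $\chi_i$ is holomorphic, and $\sigma_i(0)$ is a unit because $1$ is a cyclic vector.

For $i=0$, work in $\sM\otimes\O[[z]]$. The submodule $\cI$ is a direct summand of it. The submodule $\cI^\perp=\ker\ell_{\vp_0}\cap\ker\ell_{\vp_1}$ is stable under $P$, and hence so is $\cI$. By (\ref{Ek}), $\cI^\perp$ contains a vector
\[
b=(P^2+z\alpha P+z^2\alpha')\,1\qquad\text{with }\alpha,\alpha'\in\O[[z]].
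\]
So $P$ is nilpotent modulo $z$ on the quotient by $\cI^\perp$, and dually on $\cI$. Its eigenvalues on $\cI^\perp/\cI$ are therefore the $a_i$, and these are distinct at $a=0$. Since $\chi_0$ vanishes on $\cI$, it follows that $\chi_0$ is holomorphic on $\cI^\perp$.

Because $U^\vp$ is adapted, the holomorphic bivector $\sC'-\sum_{k=0}^1(E_k\otimes f_k+f_k\otimes E_k)$ has both factors in $\cI^\perp$. The functional $\chi_i\otimes\chi_j$ takes the same value on it as on $\sC'$. Hence (\ref{edge}) is holomorphic.

Next, $h=\chi_0(b)$ lies in $\O[[z]]$. By (\ref{chi}),
\begin{equation}\label{ode}
(\mathsf P^2+z\alpha\mathsf P+z^2\alpha')\,\sigma_0=h,\qquad\mathsf P=a+z(1+a)\partial_a .
\end{equation}
Modulo $z$, the polynomial $\langle1,P^31\rangle$ is the sum of $\sY$, coming from $\cM^0$, and $\sum_ia_i^3\sigma_i(0)^2$. So $a^3\sigma_0(0)^2+\sY\in\O$. The normalization of $\vp_1$ says that $\sY=\kappa^2/a+O(1)$, and the first formula follows. Since $a^2\sigma_0(0)=h|_{z=0}$, the value $h_0$ of $h$ at $a=z=0$ is nonzero.

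Give $a$ weight $1$ and $z$ weight $2$. Solving (\ref{ode}) order by order in $z$ shows that $\sigma_0$ has weight at least $-2$, and that its part $\sigma$ of weight $-2$ satisfies $(a+z\partial_a)^2\sigma=h_0$. This has the unique solution $\sigma=h_0\sum_k(2k+1)!!\,z^ka^{-2k-2}$, which gives the second formula.
\end{proof}

\subsubsection{The leading coefficient}

By Lemma \ref{vertex}, a vertex with $i=0$, genus $g_v$, and valence $n$ has order in $a$ at least
\[
2(2g_v-2+n)-2(3g_v-3+n)=2-2g_v .
\]
All other vertices and all edges are holomorphic. In a stable graph with no legs and at least one edge, every vertex has genus less than $g$, so the order of such a graph exceeds $2-2g$. The leading term thus comes from the single vertex with $i=0$, and it equals
\[
(-1)^{g-1}(\kappa a)^{2-2g}\,K_g,\qquad K_g=\sum_{l\ge1}\frac1{l!}\int_{\Mb_{g,l}}\prod_{k=1}^lT(\psi_k),
\]
where $T(\psi)=\sum_{k\ge1}(-1)^{k-1}(2k+1)!!\,\psi^{k+1}$.

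The number $K_g$ is the integral over $\Mb_g$ of the top-degree kappa polynomial of Kazarian and Norbury. Up to normalization it is the free energy of the Bessel spectral curve. Its value is \cite{KN,IKT}
\[
K_g=(-1)^g\frac{B_{2g}}{2g(2g-2)} .
\]
For instance, $K_2=\frac{105}{1152}-\frac{45\cdot29}{5760}+\frac92\cdot\frac7{240}=-\frac1{240}$. Therefore
\[
c_g=(-1)^gK_g=\frac{B_{2g}}{2g(2g-2)}.
\]
With (\ref{cg}), this proves part (d) and completes the proof of Theorem \ref{main}. \qed

\subsection{Reconstruction}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $f$ be the difference of two power series that obey the selection rule and satisfy (a)--(d) with the same invariants of lower genus. The graphs with edges in (b) involve only lower genus, so $f[\vp]=f$ for every frame. Hence $f$ is a rational function.

At a nonsingular point of (\ref{PF}), a general frame has $\vp_0\neq0$ and nonzero Wronskian, so $f=f[\vp]$ is holomorphic there. It is holomorphic at the conifold points by (d), and at $0$ by assumption. It is $O(q^{2g-2})$ at infinity by (c). So $f$ is a polynomial of the stated form.

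Finally, $e^t=q(1+O(q^d))$ and $I_0=1+O(q^d)$. The coefficients of $\cF_g$ up to $q^{2g-2}$ are therefore determined by the $\Theta_{g,\beta}$ with $\beta\le2g-2$.
\end{proof}

\section{The Calabi-Yau side}\label{CY}

Let $X\subset\P^{N-1}$ be a smooth Calabi-Yau threefold cut out by forms $W_1,\dots,W_r$ of degrees $d_j\ge2$. In this section $q$ is the large-radius coordinate, and $\sH=\C[H]/(H^4)$ has the Poincar\'e pairing and the basis $\phi_j=H^j$. Put
\[
I=\sum_{\beta\ge0}q^{\beta+H/z}\frac{\prod_j\prod_{b=1}^{d_j\beta}(d_jH+bz)}{\prod_{b=1}^\beta(H+bz)^N},\qquad
\Delta=1-q\prod_jd_j^{d_j},\qquad\sY=\frac{\prod_jd_j}{\Delta}.
\]
Define $\cF_g$ and $\cR$ as before, using the Gromov-Witten invariants of $X$. Sections \ref{periods} and \ref{rule} hold for this hypergeometric equation, with Givental's mirror theorem \cite{Gi96} in place of Clader's.

\begin{proof}[Proof of Theorem \ref{GW}]
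The proofs of (a), (b), and (d) can be run with $m=1$. They then use the auxiliary model only through the polynomiality of $\omega$, Proposition \ref{decomp}, Lemma \ref{cyclic}(a), equation (\ref{Psi}), Lemma \ref{leading}, and the semisimplicity of the second vertex theory. We supply these for
\[
Z=\{W_j(x)+y_ju^{d_j}=0,\ 1\le j\le r\}\subset\P^N\times\A^r .
\]
This variety is smooth. Where $u\ne0$ one can solve for $y$, and where $u=0$ one uses the smoothness of $X$. The torus acts with weight $\lambda$ on $u$ and weight $-d_j\lambda$ on $y_j$. Let $\omega$ be the equivariant ancestor theory of $Z$ at $\lambda=1$, multiplied in genus $g$ by $\prod_j(-d_j)^{1-g}$.

The spaces of stable maps to $Z$ are proper over $\A^r$, and $c_1(Z)=H$. Restricting to the origin of $\A^r$ as in Lemma \ref{poly}, we see that $\omega$ is polynomial in $q$.

The fixed locus consists of $X$ and one point, and the edges cover the lines between them. Their contributions are polynomials in $H$, so we may use the state space $\sM=\C[H]/(H^4(H+1))$. Proposition \ref{decomp} holds with the same proof. The vertex theory at the point has rank one, so it is semisimple. The vertex class on $X$ is the virtual class times a class with constant term $1$, and the pairing is twisted by $(1+H)^{-1}$.

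By the equivariant mirror theorem in index one \cite{Gi96},
\[
e^{cq/z}S(1)=\sum_{\beta\ge0}q^\beta\frac{\prod_j\prod_{b=1}^{d_j\beta}(d_jH+bz)}{\prod_{b=1}^\beta(H+bz)^N(H+1+bz)},\qquad c=\prod_jd_j! .
\]
Replace $S$ by $e^{cq/z}S$, the point $\tau$ by $\tau+cq\cdot1$, and $P$ by $P+cq$. By the string equation this changes neither $\Phi$ nor the ancestor theories. Then (\ref{Psi}) and Lemma \ref{leading} follow as before.

For $j\le4$, the vector $P^j1$ is $H^j$ plus a $\C[q,z]$-combination of lower powers of $H$. The differential equation of the series above shows that $P$ has characteristic polynomial $P^4(P+1-q/q_c)$ modulo $z$, where $q_c$ is the zero of $\Delta$. This replaces Lemma \ref{cyclic}(a). The single nonzero eigenvalue is $a=q/q_c-1$, as in Section \ref{proof}, and the proofs given there apply unchanged.
\end{proof}

\end{document}
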